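\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\dbar}{\overline\partial}
\newcommand{\M}{\mathcal M}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Gleason's problem on $C^r$ pseudoconvex domains]
{Counterexamples to Gleason's problem on bounded pseudoconvex domains with $C^r$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all integers $r\ge2$ and $n>128r$ we construct a bounded domain
$\Omega\Subset\C^n$ with a plurisubharmonic defining function of class $C^r$
on which Gleason's problem has a negative answer, both for $A(\Omega)$ and for
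$H^\infty(\Omega)$. The Corona theorem fails there over an interior point $a$,
for the generators $z_1-a_1,\ldots,z_n-a_n$ and one further bounded function.
We also give a pseudoconvex domain in $\C^4$ with $C^\infty$ boundary on which
the cluster value theorem fails.
\bigskip

\noindent{\textsc{Mathematics Subject Classification} (2020):
32A38, 32A35, 32T27, 46J15.}

\smallskip

\noindent{\textsc{Keywords}: Gleason's problem, Corona problem, cluster values,
Hardy spaces.}
\end{abstract}
\maketitle

\section{Introduction}

By Carleson's theorem \cite{Carleson}, finitely many bounded holomorphic
functions on the disc generate the unit ideal as soon as their joint modulus is
bounded below. Sibony \cite{Sibony87} and Forn{\ae}ss--Sibony \cite{FS} showed
that this is false on some smoothly bounded pseudoconvex domains. An estimate in
Hardy spaces does survive. Extending the work of Andersson \cite{Andersson} and
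Chen--Xing \cite{ChenXing}, Xing \cite{Xing} proved that on every bounded
pseudoconvex domain $\Omega$ with $C^2$ boundary the equation $g\cdot h=f$ can be
solved in $H^p(\Omega)$, $0<p\le2$, whenever
\begin{equation}\label{eq:data}
 g\in H^\infty(\Omega)^m,\qquad \inf_\Omega|g|>0 .
\end{equation}
He also gave an example in which this fails for all $p>2$. In these
counterexamples the generators behave wildly near the boundary. One may hope that
bounded division remains possible when the generators are as simple as they can be.

Two classical problems make this hope precise. Let
$A(\Omega)=\mathcal O(\Omega)\cap C(\overline\Omega)$ and $a\in\Omega$.
\emph{Gleason's problem} \cite{Gleason} asks whether every $f$ in $A(\Omega)$, or
in $H^\infty(\Omega)$, with $f(a)=0$ can be written as
\begin{equation}\label{eq:Gleason}
 \sum_{\nu=1}^n(z_\nu-a_\nu)h_\nu=f
\end{equation}
with $h_\nu$ in the same algebra. In its original form it asks only whether the
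maximal ideal of $a$ is finitely generated. The \emph{cluster value problem} is
the Corona problem in which all generators but one are affine. It asks whether
\begin{equation}\label{eq:cluster}
 \sum_{\nu=1}^n(z_\nu-a_\nu)h_\nu+(1-u)h_0=1
\end{equation}
has a bounded holomorphic solution whenever $a\in\overline\Omega$,
$u\in H^\infty(\Omega)$, and $1$ is not a cluster value of $u$ at $a$. At interior
points it is weaker than Gleason's problem for $H^\infty(\Omega)$.

Gleason's problem was solved by Leibenzon for convex domains with $C^2$ boundary
(see \cite{Henkin}), and by Lemmers--Wiegerinck \cite{LW} for linearly convex
domains with $C^{1+\epsilon}$ boundary. For strongly pseudoconvex domains see
Kerzman--Nagel \cite{KN} and \O vrelid \cite{Ovrelid}; the latter needs only a
$C^2$ boundary. In $\C^2$, Forn{\ae}ss--\O vrelid \cite{FO} treated pseudoconvex
domains with real-analytic boundary, and Noell \cite{Noell} those of finite type.
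Sup-norm estimates for $\dbar$ also give a positive answer, see for instance
\cite{Clos}. Such estimates can fail \cite{Sibony80}, even in the finite type case
\cite{Du}, but Gleason's problem involves only very special $\dbar$-data.
Backlund--F\"allstr\"om \cite{BF} found counterexamples among pseudoconvex domains
with irregular boundary. We know of no earlier counterexample with $C^2$ boundary.

We show that no finite degree of smoothness suffices. Write
$d(z)=\operatorname{dist}(z,\partial\Omega)$.

\begin{theorem}\label{th:main}
Let $r\ge2$ and $n>128r$ be integers, and put $\sigma=1/(5r)$. There are a bounded
domain $\Omega\Subset\C^n$, with a plurisubharmonic defining function of class
$C^r$, and a point $a\in\Omega$ with the following properties.
\begin{enumerate}
\item[(i)] There is $u\in H^\infty(\Omega)$ with $u(a)=0$ for which
\eqref{eq:cluster} has no holomorphic solution with $|h|=O(d^{-\sigma})$.
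\item[(ii)] There is $f\in A(\Omega)$, H\"older continuous of order $\sigma$ and
with $f(a)=0$, for which \eqref{eq:Gleason} has no holomorphic solution with
$|h|=O(d^{-\sigma})$.
\item[(iii)] The maximal ideal of $a$ in $A(\Omega)$ is not finitely generated.
\end{enumerate}
\end{theorem}

Functions in $H^p(\Omega)$ are $O(d^{-n/p})$, so neither equation has a solution in
$H^p(\Omega)$ for $5rn\le p\le\infty$. The generators in (i) satisfy
\eqref{eq:data}, so by \cite{Xing} solutions of \eqref{eq:cluster} do exist for
$p\le2$. Part (i) also says that the spectrum of $H^\infty(\Omega)$ contains a point
of the corona lying over the \emph{interior} point $a$. In other respects $\Omega$
is very tame. Its closure is polynomially convex, polynomials are dense in
$A(\Omega)$, and it can be taken arbitrarily $C^r$-close to a smooth convex domain.
In particular, (ii) is incompatible with the assertion of \cite[Theorem~2.1]{Patel}
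for domains with a Stein neighborhood basis.

The dimension in Theorem~\ref{th:main} grows with $r$, and we do not decide
Gleason's problem for $C^\infty$ boundaries. For such boundaries we settle the
cluster value problem, which has a positive answer in the strongly pseudoconvex
case \cite{McDonald}. Proposition~\ref{prop:smooth} gives a pseudoconvex domain in
$\C^4$ with $C^\infty$ boundary and generators $z_1,z_2,1-u$ for which the Corona
problem has no solution in any $H^p$, $p>2$.

The proofs use Cole's device of averaging over roots \cite[Chapter~4]{Gamelin},
which also underlies the example in \cite{Xing}, and Hartogs domains with thin
spikes in the manner of \cite{Sibony80,FS}. Averaging turns a solution into
holomorphic functions on the boundary of a bidisc with small holes, and Hartogs'
phenomenon then gives a contradiction. To reach an interior point, we need a bidisc
that passes through it and is tangent to $\partial\Omega$, to high order, along its
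whole boundary. The Hopf lemma forbids this for a bidisc that is smooth up to its
boundary. The new ingredient is a very rough bidisc, invariant under a quadratic
map, together with a $C^r$ plurisubharmonic function built from the iterates of
that map (Lemmas~\ref{lem:disc}--\ref{lem:phi}). The map is a non-invertible
relative of the shift-like maps of \cite{BP}.

\section{Preliminaries}

We write points of $\C^n$ as $z=(x,w)\in\C^{n-1}\times\C$. The Euclidean norm is
$|\cdot|$ and the maximum norm is $\|\cdot\|$. Positive constants $c,C$ may depend
on the domain and on a hypothetical solution $h$, but never on the indices $i,j,J$.
As in \cite{Xing}, $H^p(\Omega)$ consists of the holomorphic functions whose $L^p$
norms over the level sets $\{\rho=-\epsilon\}$ of a defining function stay bounded
as $\epsilon\downarrow0$.

\subsection{Hartogs domains}
Given $R>0$, fix a smooth convex nondecreasing function $\kappa$ which vanishes
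precisely on $(-\infty,R^2]$ and has $\kappa((R+1)^2)=1$. For a plurisubharmonic
$\phi\in C^r(\C^{n-1})$, $2\le r\le\infty$, put
\begin{equation}\label{eq:domain}
 \Omega=\{\rho<0\},\qquad \rho(x,w)=|w|^2e^{2\phi(x)}+\kappa(|x|^2)-1 .
\end{equation}
Thus $|w|e^{\phi}<1$ on $\Omega$, and this inequality describes $\Omega$ over
$\{|x|\le R\}$.

\begin{lemma}\label{lem:Hartogs-domain}
The set $\Omega$ is a bounded domain, and $\rho$ is a plurisubharmonic defining
function of class $C^r$. The closure $\overline\Omega$ is polynomially convex, and
polynomials are dense in $A(\Omega)$.
\end{lemma}

\begin{proof}
We have $\Omega=\{x\in\mathbb B,\ |w|<\lambda(x)\}$, where
$\mathbb B=\{|x|<R+1\}$ and $\lambda=e^{-\phi}(1-\kappa)^{1/2}$. At a boundary
point, $\partial\rho/\partial w\ne0$ if $w\ne0$, and $\kappa'>0$ if $w=0$. Since
$\rho$ is plurisubharmonic on $\C^n$, the compact set
$\overline\Omega=\{\rho\le0\}$ is polynomially convex.

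Taking Fej\'er means in $w$, we need only approximate functions
$w^lb(x)\in A(\Omega)$ with $b\in\mathcal O(\mathbb B)$. If $l=0$, then $b$ is
continuous on $\overline{\mathbb B}$. If $l\ge1$, then $|b|\lambda^l\to0$ at
$\partial\mathbb B$, and $\lambda(x)\le C\lambda(tx)$ for $0\le t\le1$. In both cases
$w^lb(tx)\to w^lb(x)$ uniformly on $\Omega$ as $t\uparrow1$. Finally, $b(tx)$ is a
uniform limit of polynomials on $\mathbb B$.
\end{proof}

\subsection{Regularized maxima}
Fix $\varepsilon=10^{-3}$ and a smooth even probability density $\varrho$ supported
in $[-\varepsilon,\varepsilon]$. For a finite set $I$ and widths $c_i>0$, put
\[
 \M(t_i:i\in I)=\int\max_{i\in I}(t_i+c_iy_i)\prod_{i\in I}\varrho(y_i)\,dy_i ;
\]
see \cite[Chapter~I, \S5]{Demailly}. This function is smooth, convex and
nondecreasing in each variable, so it preserves plurisubharmonicity. It is at least
$\max t_i$, and $\M(t)=t$ for a single variable. The variable $t_i$ may be omitted if
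$t_i+\varepsilon c_i\le t_l-\varepsilon c_l$ for some $l\in I$. The derivatives of
$\M$ of order $q\ge1$ are at most $C(\min c_i)^{1-q}$, where $C$ depends only on $q$
and $|I|$.

\subsection{Hartogs' phenomenon with small holes}
For an integer $D\ge1$ and $0<\eta\le1/2$, let
\[
 \Sigma(D,\eta)=\bigl\{(s,t)\in\C^2:\ |s|\le1,\ |t|\le e^{1/D},\
 \max(|s|,|t|)\ge1,\ |s^D-t^D|\ge\eta\bigr\}.
\]
Let $I_\pm(b)$ be the mean value of $b$ over the torus
$\{|s|=1,\ |t|=e^{\pm1/D}\}$.

\begin{lemma}\label{lem:holes}
If $b$ is holomorphic near $\Sigma=\Sigma(D,\eta)$, then
\[
 I_-(tb)=0,\qquad |I_-(sb)|\le2\eta\sup_\Sigma|b| .
\]
\end{lemma}

\begin{proof}
The set $\Sigma$ contains $\{|s|=1,\ |t|\le e^{-1/D}\}$ and
$\{|s|\le1,\ |t|=e^{1/D}\}$. Hence $I_-(tb)=0$ and $I_+(sb)=0$. For fixed $s$ with
$|s|=1$, it also contains the annulus $e^{-1/D}\le|t|\le e^{1/D}$ minus the $D$ holes
$\{|(t/s)^D-1|<\eta\}$. The integral of $|dt/t|$ over the boundaries of all the holes
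equals $\int_{|\zeta-1|=\eta}|d\zeta/\zeta|\le4\pi\eta$. Cauchy's theorem, applied to
$sb\,dt/t$, gives $|I_+(sb)-I_-(sb)|\le2\eta\sup_\Sigma|b|$.
\end{proof}

\begin{lemma}\label{lem:average}
Let $1\le\Delta\le k$ be integers, let $\lambda\in\C\setminus\{0\}$, and put
\[
 S=\{(s,t,w):\ (s,t)\in\Sigma(D,\eta),\ w^k(s^D-t^D)=\lambda\}.
\]
Suppose that $1\le|w|^\Delta\le e^3$ on $S$. Then there is a linear functional $\ell$
on the functions holomorphic near $S$ such that $\ell(1)=1$,
$|\ell(b)|\le C\sup_S|b|$, and
\[
 |\ell(sb)|+|\ell(tb)|+|\ell((w-1)b)|\le C\bigl(\eta+\Delta^{-1/2}\bigr)\sup_S|b| .
\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Let $\pi(w)=1+w+\dots+w^{\Delta-1}$, and define
\[
 Tb(s,t)=\frac1{k\Delta}\sum_{w^k(s^D-t^D)=\lambda}b(s,t,w)\,\pi(w)\pi(1/w).
\]
This function is holomorphic near $\Sigma(D,\eta)$. The sum of $w^l$ over the $k$
roots vanishes for $0<|l|<k$, so $T1=1$. By orthogonality, the mean values of
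$|\pi(w)|^2$ and $|\pi(1/w)|^2$ over the roots are at most $e^6\Delta$. Moreover,
$(w-1)\pi(w)=w^\Delta-1$ is bounded on $S$. The Cauchy--Schwarz inequality gives, on
$\Sigma(D,\eta)$,
\[
 |Tb|\le C\sup_S|b|,\qquad |T((w-1)b)|\le C\Delta^{-1/2}\sup_S|b| .
\]
Since $T$ commutes with multiplication by $s$ and $t$, Lemma~\ref{lem:holes} shows
that $\ell=I_-\circ T$ has the required properties.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}

Put
\[
 N=64r,\qquad \beta=10^{-3},\qquad \theta=\tfrac34,\qquad
 \Gamma=(8/\beta)^{1/(N-1)} .
\]
Then $0.140<r\log\Gamma<0.142$, while $0.287<\log(4/3)<0.288$. Therefore
\begin{equation}\label{eq:numbers}
 \theta\,\Gamma^{2r}<1,\qquad \theta^{-2\sigma}<\Gamma .
\end{equation}
We carry out the proof for $n=2N+1$. For larger $n$ one appends variables to $x$.
The functions $\phi$ and $u_j$ below are then taken independent of the new variables,
and the sets $S_j$ are placed where these variables vanish.

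Write $x\in\C^{2N}$ as $(X_0,\ldots,X_{N-1})$ with $X_i\in\C^2$. Define further
polynomial maps $X_i:\C^{2N}\to\C^2$ by
\begin{equation}\label{eq:recursion}
 X_{i+1}=X_i^2+\beta X_{i+N},\qquad i\ge0,
\end{equation}
where the square is taken componentwise. The map $P=(X_1,\ldots,X_N)$ satisfies
$X_i\circ P=X_{i+1}$. The point of \eqref{eq:recursion} is that $X_i$ has derivatives
of size only $\Gamma^i$ along bounded orbits, although it oscillates like $s^{2^i}$
on the disc given by the next lemma.

\begin{lemma}\label{lem:disc}
There is $\gamma$ in the disc algebra, with $|\gamma|\le2\beta$, such that
$\psi(s)=se^{\gamma(s)}$ satisfies $\psi(s^2)=\psi(s)^2+\beta\psi(s^{2^N})$.
Consequently, for $|s|,|t|\le1$ there is a point $x\in\C^{2N}$ with
\[
 X_i(x)=\bigl(\psi(s^{2^i}),\psi(t^{2^i})\bigr)\qquad\text{for all }i\ge0 .
\]
\end{lemma}

\begin{proof}
It suffices to solve
\[
 \gamma(s)=\tfrac12\gamma(s^2)+\tfrac12\log\Bigl(1-\beta s^{2^N-2}
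 e^{\gamma(s^{2^N})-\gamma(s^2)}\Bigr).
\]
On the closed ball of radius $2\beta$ in the disc algebra, the logarithm has modulus
at most $2\beta$. So the right-hand side maps this ball into itself, with Lipschitz
constant at most $\frac12+2\beta$, and it has a fixed point. For the last assertion,
use the stated formula to define $x=(X_0,\ldots,X_{N-1})$ and apply
\eqref{eq:recursion}.
\end{proof}

If $\mu_i=2\beta^{-1}\max(1,\|X_0\|,\ldots,\|X_i\|)$, then \eqref{eq:recursion} gives
$\mu_{i+N-1}\le\mu_i^2$ for $i\ge N-1$. Hence
$\log^+\|X_i\|=O(2^{i/(N-1)})$ locally uniformly, and
\[
 G=\sum_{i\ge0}\bigl(\tfrac78\bigr)^i\log^+\frac{\|X_i\|}2
  =\log^+\frac{\|X_0\|}{2}+\tfrac78\,G\circ P
\]
is a continuous plurisubharmonic function on $\C^{2N}$. Put
$\gamma_0=(7/8)^N\log(3/2)$. At points where $G\le\gamma_0$ we have
\begin{equation}\label{eq:small-G}
 \|X_l\|\le3\quad(l\le N),\qquad \|X_1-X_0^2\|\le3\beta,\qquad
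 \|X_0\|<2,\qquad G=\tfrac78\,G\circ P .
\end{equation}
Define an open set $U$, a compact subset $U'$, and an exit time by
\[
\begin{gathered}
 U=\{\|X_0\|>\tfrac13,\ G<\gamma_0\},\qquad
 U'=\{\|X_0\|\ge\tfrac12,\ G\le\tfrac12\gamma_0\},\\
 \tau(x)=\inf\{i\ge0:P^ix\notin U\}\in[0,\infty].
\end{gathered}
\]
The sets $\{\tau\ge i\}$ are open. By \eqref{eq:small-G}, both $U$ and $P(U)$ lie in
the polydisc $Q=\{\|x\|\le3\}$. Finally, with $A=6+70/\gamma_0$, put
\[
 V=\max(\log\|X_0\|,-3)-1+AG .
\]

\begin{lemma}\label{lem:orbit}
There is an integer $m\ge1$ such that the following hold for all integers
$0\le i<l\le\tau(x)$.
\begin{enumerate}
\item[(a)] If $P^ix\notin U'$, then
$\theta^lV(P^lx)\le\theta^iV(P^ix)-\theta^i/20$.
\item[(b)] If $l-i\ge m$, then $\theta^iV(P^ix)\le\theta^lV(P^lx)-\theta^i/20$.
\item[(c)] For $q\ge1$, the derivatives of $P^l$ of order $q$ at $x$ are at most
$C_q\Gamma^{lq}$.
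\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b) we may assume that $i=0$; then $x\in U$. Note that
\[
 AG-4\le V\le\log2-1+(A+1)G\le(A+1)G,\qquad G\circ P\le\tfrac87G .
\]

(a) Suppose first that $G(x)>\gamma_0/2$. Then
$\theta^lV(P^lx)\le\frac67(A+1)G(x)$, and so
\[
 V(x)-\theta^lV(P^lx)\ge\tfrac17(A-6)G(x)-4\ge1 .
\]
Otherwise $t=\|X_0(x)\|$ lies in $(\frac13,\frac12)$. By \eqref{eq:small-G},
$\|X_1(x)\|\le t^2(1+27\beta)<\frac13$. Hence $Px\notin U$ and $l=1$. Since
$\theta G(Px)\le G(x)$ and $2\log t>-3$,
\[
 V(x)-\theta V(Px)\ge\log t-1-\tfrac34(2\log t+27\beta-1)
 \ge\tfrac12\log2-0.271>\tfrac1{20}.
\]

(b) By \eqref{eq:small-G}, $G(x)\le(7/8)^{l-1}\gamma_0$. Thus
$V(x)\le\log2-1+(A+1)(7/8)^{l-1}\gamma_0$, whereas
$\theta^lV(P^lx)\ge-4\theta^l$. Since $\log2-1<-0.3$, any sufficiently large $m$
will do.

(c) We have $\|X_\nu(x)\|\le3$ for $\nu<l+N$. Let
$\|x'-x\|\le\Gamma^{-l-N}$ and $\delta_\nu=\|X_\nu(x')-X_\nu(x)\|$. We claim that
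$\delta_\nu\le\Gamma^\nu\|x'-x\|\le1$ for $\nu<l+N$. This is clear for $\nu<N$, and
the induction step is
\[
 \delta_{\nu+N}\le\beta^{-1}(\delta_{\nu+1}+7\delta_\nu)
 \le\Gamma^{N-1}\Gamma^{\nu+1}\|x'-x\| .
\]
So $\|P^lx'\|\le4$, and Cauchy's estimates give (c).
\end{proof}

We now replace $V$ by smooth approximations, a different one for each iterate. There
is a smooth plurisubharmonic function $\widetilde G\ge0$ on $\C^{2N}$ which vanishes on
$\{G=0\}$ and satisfies $A|\widetilde G-G|\le\varepsilon/2$ on $Q$. To obtain it,
mollify $G$ and compose with a smooth convex nondecreasing function that vanishes near
$(-\infty,0]$ and is uniformly close to $\max(t,0)$. For a large integer $L_0\ge2000$
and $j\ge0$, put
\[
\begin{gathered}
 L_j=L_0(j+1)^2,\qquad \eta_j=\Gamma^{-j},\qquad
 k_j=\lceil L_j\theta^{-j}\rceil,\\
 E_j(y_1,y_2)=\bigl(y_1^{L_j}-y_2^{L_j},\ \eta_jy_1^{L_j},\ \eta_jy_2^{L_j},\
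 e^{-3L_j}\bigr),\\
 V_j=\frac{\log|E_j(X_0)|-L_j+AL_j\widetilde G}{k_j\theta^j},\qquad
 v_j=\theta^j\,V_j\circ P^j .
\end{gathered}
\]
The functions $v_j$ are smooth and plurisubharmonic on $\C^{2N}$. With
$\mu=\max(\|y\|,e^{-3})$ we have
$\eta_j\mu^{L_j}\le|E_j(y)|\le3\mu^{L_j}$. Hence $L_0$ can be fixed so that
\begin{equation}\label{eq:close}
 |V_j-V|\le\varepsilon\quad\text{on }Q,\qquad j\ge0 .
\end{equation}
Moreover, $|E_j|\le C\mu^{L_j}$ on the polydisc of radius $1/L_j$ about $y$. By
Cauchy's estimates, the derivatives of $\log|E_j|$ of order $q\ge1$ are at most
$C_q(L_j/\eta_j)^q$. Together with Lemma~\ref{lem:orbit}(c) this gives
\begin{equation}\label{eq:derivatives}
 |\nabla^qv_j|\le C\theta^j\bigl(L_j\Gamma^{2j}\bigr)^q
 \quad\text{on }\{\tau\ge j\},\qquad j\ge1,\quad 0\le q\le r .
\end{equation}
By \eqref{eq:close} and Lemma~\ref{lem:orbit}, for $0\le i<l\le\tau(x)$ we have
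\begin{align}
 v_l(x)&\le v_i(x)-\theta^i/25&&\text{if }P^ix\notin U',\label{eq:late}\\
 v_i(x)&\le v_l(x)-\theta^i/25&&\text{if }l-i\ge m.\label{eq:early}
\end{align}

\begin{lemma}\label{lem:phi}
Give the $i$th variable of $\M$ the width $\theta^i$. The functions
\[
 \phi_J(x)=\M\bigl(v_i(x):0\le i\le\min(\tau(x),J)\bigr)
\]
are smooth and plurisubharmonic, and they converge in $C^r$ to a plurisubharmonic
function $\phi$ on $\C^{2N}$. We have $\phi\ge v_i$ on $\{\tau\ge i\}$.
\end{lemma}

\begin{proof}
Fix $x_0$ and let $t=\min(\tau(x_0),J)$. For $x$ near $x_0$ we have $\tau(x)\ge t$. If
$t<J$, then also $P^tx\notin U'$, since $P^tx_0\notin U$. As $1/25>2\varepsilon$,
inequality \eqref{eq:late} then lets us omit all indices greater than $t$. So
$\phi_J=\M(v_0,\ldots,v_t)$ near $x_0$, and $\phi_J$ is smooth and plurisubharmonic.

Let $J\ge m$. The difference $\phi_{J+1}-\phi_J$ vanishes outside the open set
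$\{\tau>J\}$. On this set, \eqref{eq:early} shows that
\[
 \phi_J=\M(v_{J-m+1},\ldots,v_J),\qquad
 \phi_{J+1}=\M(v_{J-m+2},\ldots,v_{J+1}).
\]
The derivatives of order $q\ge1$ of these regularized maxima are $O(\theta^{J(1-q)})$.
The chain rule and \eqref{eq:derivatives} therefore give
\[
 \|\phi_{J+1}-\phi_J\|_{C^r}\le C L_J^r\bigl(\theta\Gamma^{2r}\bigr)^J .
\]
This is summable by \eqref{eq:numbers}. The last assertion holds because $\M\ge\max$.
\end{proof}

Let $\Omega$ be the domain \eqref{eq:domain} for this $\phi$, with $R$ so large that
$Q\subset\{|x|\le R\}$. Let
\[
 a=(0,1)\in\C^{2N}\times\C .
\]
Since $\tau(0)=0$, we have $\phi(0)=V_0(0)\le-4+\varepsilon$. Hence $a\in\Omega$.

Choose $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $U'$. For $j\ge1$
write $X_j=(X_j',X_j'')$ and put
\[
 \chi_j=\prod_{i<j}\chi\circ P^i,\qquad
 F_j=e^{-L_j}\bigl((X_j')^{L_j}-(X_j'')^{L_j}\bigr).
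\]
Then $\operatorname{supp}\chi_j\subset\{\tau\ge j\}$, and $|F_j|\le e^{k_jv_j}$
everywhere.

\begin{lemma}\label{lem:uj}
For $j\ge1$ there are functions $u_j$, holomorphic on a convex neighborhood of
$\overline\Omega$, such that $u_j(a)=0$ and, on $\Omega$,
\[
 |u_j-8w^{k_j}\chi_jF_j|\le Ce^{-j^2},\qquad \sum_j|u_j|\le C,\qquad
 |u_j(z)-u_j(z')|\le Ck_j|z-z'| .
\]
\end{lemma}

\begin{proof}
Write $k=k_j$ and $L=L_j$. If $d\chi_j(x)\ne0$, then $\tau(x)\ge j$ and
$P^ix\notin U'$ for some $i<j$. By \eqref{eq:late},
$v_j\le v_i-\theta^i/25\le\phi-\theta^j/25$ at $x$. Since $k\theta^j\ge L$,
Lemma~\ref{lem:orbit}(c) yields
\[
 |F_j\dbar\chi_j|\le Cj\Gamma^je^{-L/25}e^{k\phi}.
\]
H\"ormander's theorem \cite[Theorem~2.2.3]{Hormander} states that on a bounded
pseudoconvex domain $\dbar$ can be solved in $L^2$ with any plurisubharmonic weight,
with a constant depending only on the diameter. Apply it on the ball $\{|x|<R+4\}$ with
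the weight $2k\phi$. We get a smooth $g_j$ with
\[
 \dbar g_j=F_j\dbar\chi_j,\qquad \|g_je^{-k\phi}\|_{L^2}\le Cj\Gamma^je^{-L/25}.
\]
On a ball $B$ of radius $1/k$ about a point $x$ with $|x|\le R+2$, the oscillation of
$k\phi$ is bounded. The standard interior estimate
\[
 |g_j(x)|\le C\bigl(k^{2N}\|g_j\|_{L^2(B)}+k^{-1}\sup\nolimits_B|\dbar g_j|\bigr)
\]
gives
\[
 |g_j|e^{-k\phi}\le Ck^{2N}j\Gamma^je^{-L/25}\le Ce^{-j^2}
 \qquad(|x|\le R+2),
\]
because $\log k=O(j)$ and $L/25\ge2j^2$. Set
$\tilde u_j=8w^k(\chi_jF_j-g_j)$ and $u_j=\tilde u_j-\tilde u_j(a)$. As $\chi_j(0)=0$,
we have $|\tilde u_j(a)|\le Ce^{-j^2}$. This proves the first estimate.

Next, $|\chi_jF_j|\le e^{k\phi}$ everywhere, and $\chi_j=0$ where $\tau<j$. By
\eqref{eq:early}, $|F_j|\le e^{k\phi-L/25}$ where $\tau\ge j+m$. Hence at each point of
$\Omega$ we have $|u_j|\le Ce^{-j^2}$ for all but at most $m$ indices $j$, and
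$|u_j|\le C$ for the remaining ones. This proves the second estimate.

Finally, $|w|e^\phi\le1+C/k$ within distance $1/k$ of $\Omega$. So $|u_j|\le C$ there,
and Cauchy's estimates give the third assertion.
\end{proof}

\begin{proposition}\label{prop:functional}
For every large $j$ there are a compact set $S_j\subset\Omega$ and a linear functional
$\ell_j$ on $\mathcal O(\Omega)$ with the following properties. On $S_j$,
\[
 d\ge c/k_j,\qquad \tau=j+1,\qquad 8w^{k_j}\chi_jF_j=1 .
\]
Moreover, $\ell_j(1)=1$, and for $h\in\mathcal O(\Omega)$ and $1\le\nu\le n$,
\[
 |\ell_j(h)|\le C\sup_{S_j}|h|,\qquad
 |\ell_j((z_\nu-a_\nu)h)|\le C\eta_j\sup_{S_j}|h| .
\]
\end{proposition}

\begin{proof}
Write $k=k_j$, $L=L_j$, $\eta=\eta_j\le\frac12$, $K=2^j$, $D=KL$ and
$\Sigma=\Sigma(D,\eta)$. We have $|\psi(s)-s|<0.003$ on the closed unit disc. By
Rouch\'e's theorem, $\psi$ has a holomorphic inverse on $\{|\zeta|<0.99\}$. For
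$|s|^K<2$ put
\[
 \xi(s)=s\exp\Bigl(-\tfrac1K\bigl[\tfrac34+
 \gamma\bigl(\psi^{-1}(e^{-3/4}s^K)\bigr)\bigr]\Bigr).
\]
Then $\xi(s)^K=\psi^{-1}(e^{-3/4}s^K)$, so $|\xi(s)|<1$; also $|\xi(s)|\le|s|$. Let
$\Psi(s,t)\in\C^{2N}$ be the point that Lemma~\ref{lem:disc} associates with
$(\xi(s),\xi(t))$. The map $\Psi$ is holomorphic, and
\begin{equation}\label{eq:Xj}
 X_j(\Psi(s,t))=e^{-3/4}(s^K,t^K).
\end{equation}
Each coordinate of $\Psi$ has the form $s\,b(s)$ or $t\,b(t)$, with $b$ holomorphic
and $|b|\le2$.

We compute $\phi$ at $x=\Psi(s,t)$ for $(s,t)\in\Sigma$. Since $|\psi|<2$, the functions
$G$ and $\widetilde G$ vanish along the orbit of $x$. Since
$1\le\max(|s|,|t|)^K\le e^{1/L}$ and $|\gamma|\le2\beta$,
\[
 \bigl|\log\|X_i(x)\|+\tfrac34\,2^{i-j}\bigr|\le0.007,\qquad 0\le i\le j+1 .
\]
It follows that $P^ix\in U'$ for $i<j$, that $P^jx\in U$, and that $P^{j+1}x\notin U$.
Thus $\chi_j(x)=1$ and $\tau(x)=j+1$. By \eqref{eq:close}, for $|y|\le\varepsilon$ and
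$i\le j+1$,
\[
 v_i(x)+\theta^iy=-\theta^i\bigl(1+\tfrac34\,2^{i-j}+\delta\bigr),\qquad
 |\delta|\le0.01 .
\]
For $i=j$ this is at least $-1.76\,\theta^j$. For $i=j+1$, $i=j-1$, $i=j-2$ and
$i\le j-3$, it is at most $-1.86\,\theta^j$, $-1.82\,\theta^j$, $-2\theta^j$ and
$-2\theta^j$, respectively. So all indices other than $j$ may be omitted from $\M$, and
$\phi(x)=v_j(x)$. In other words, $e^{k\phi(x)}=e^{-L}|E_j(X_j(x))|$.

By \eqref{eq:Xj}, $F_j(x)=e^{-7L/4}(s^D-t^D)$. On $\Sigma$ we have $|s|^D\le1$,
$|t|^D\le e$ and $|s^D-t^D|\ge\eta\ge e^{-L}$. The definition of $E_j$ now gives
\begin{equation}\label{eq:on-shell}
 e^{k\phi(x)}\le4|F_j(x)|,\qquad e^{-3L}\le8|F_j(x)|\le1 .
\end{equation}
Define
\[
 S_j=\{(\Psi(s,t),w):\ (s,t)\in\Sigma,\ 8w^kF_j(\Psi(s,t))=1\}.
\]
By \eqref{eq:on-shell}, $(|w|e^\phi)^k\le\frac12$ on $S_j$. As $\Psi(\Sigma)\subset Q$,
it follows that $\rho\le-c/k$ on $S_j$. Hence $S_j\subset\Omega$, and $d\ge c/k$ there.

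Also, $1\le|w|^k\le e^{3L}$ on $S_j$. The integer $\Delta=\lfloor\theta^{-j}\rfloor$ is
at most $k/L$, so $1\le|w|^\Delta\le e^3$. By \eqref{eq:numbers},
$\Delta^{-1/2}\le2\theta^{j/2}\le2\eta$. Let $\ell$ be the functional of
Lemma~\ref{lem:average} with $\lambda=e^{7L/4}/8$, and put
$\ell_j(h)=\ell\bigl(h(\Psi(s,t),w)\bigr)$. The functions $z_\nu-a_\nu$ pull back to
$s\,b(s)$, $t\,b(t)$ or $w-1$, so the required estimates follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lem:Hartogs-domain}, $\Omega$ has a plurisubharmonic defining function of
class $C^r$. Each $u_j$ vanishes at $a$ and is holomorphic on a convex neighborhood of
$\overline\Omega$. Integrating along segments from $a$, we can write
\[
 u_j=\sum_\nu(z_\nu-a_\nu)q_{j,\nu},\qquad q_{j,\nu}\in H^\infty(\Omega).
\]
Choose an infinite set $\mathcal J$ of large integers, no two of them consecutive, so
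sparse that
\[
 \sum_{i\in\mathcal J,\ i<j}\ \sum_\nu\sup_\Omega|q_{i,\nu}|\le j,\qquad j\in\mathcal J .
\]
All sums below run over $\mathcal J$. Let $j\in\mathcal J$. For
$h\in\mathcal O(\Omega)$ and constants $|c_i|\le1$, Proposition~\ref{prop:functional}
gives
\begin{equation}\label{eq:earlier}
 \Bigl|\ell_j\Bigl(h\sum_{i<j}c_iu_i\Bigr)\Bigr|\le Cj\eta_j\sup_{S_j}|h| .
\end{equation}
On $S_j$ we have $\tau=j+1$, so $\chi_i=0$ there for all $i\in\mathcal J$ with $i>j$. By
Lemma~\ref{lem:uj},
\begin{equation}\label{eq:later}
 |u_j-1|+\sum_{i>j}|u_i|\le Ce^{-j^2}\quad\text{on }S_j .
\end{equation}
Finally, $k_j\le2L_j\theta^{-j}$, so \eqref{eq:numbers} implies
\begin{equation}\label{eq:limit}
 \bigl(j\eta_j+e^{-j^2}\bigr)k_j^{2\sigma}\longrightarrow0\qquad(j\to\infty).
\end{equation}

(i) By Lemma~\ref{lem:uj} and Vitali's theorem, $u=\sum u_j$ belongs to
$H^\infty(\Omega)$, and $u(a)=0$. Suppose that \eqref{eq:cluster} has a holomorphic
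solution with $|h|\le Cd^{-\sigma}$. Then $|h|\le Ck_j^\sigma$ on $S_j$. Apply $\ell_j$
to \eqref{eq:cluster}. Proposition~\ref{prop:functional}, \eqref{eq:earlier} and
\eqref{eq:later} yield
\[
 1\le C\bigl(j\eta_j+e^{-j^2}\bigr)k_j^\sigma,\qquad j\in\mathcal J .
\]
This contradicts \eqref{eq:limit}.

(ii) Put $f=\sum k_j^{-\sigma}u_j$, so that $f(a)=0$. Since $k_{j+1}\ge\frac54k_j$,
Lemma~\ref{lem:uj} gives
\[
 |f(z)-f(z')|\le C\sum k_j^{-\sigma}\min(1,k_j|z-z'|)\le C|z-z'|^\sigma .
\]
By \eqref{eq:earlier} and \eqref{eq:later},
$|\ell_j(f)-k_j^{-\sigma}|\le C(j\eta_j+e^{-j^2})$. If \eqref{eq:Gleason} had a
holomorphic solution with $|h|\le Cd^{-\sigma}$, we would also have
$|\ell_j(f)|\le C\eta_jk_j^\sigma$. Together these give
$1\le C(j\eta_j+e^{-j^2})k_j^{2\sigma}$, which again contradicts \eqref{eq:limit}.

(iii) Suppose that the maximal ideal $\mathfrak m$ of $a$ in $A(\Omega)$ is generated by
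$f_1,\ldots,f_l$. Then $h\mapsto\sum f_ih_i$ maps $A(\Omega)^l$ onto $\mathfrak m$.
Surjectivity is an open condition on bounded operators between Banach spaces. By
Lemma~\ref{lem:Hartogs-domain}, we may therefore replace the $f_i$ by polynomials
vanishing at $a$. Then $\mathfrak m$ is generated by the functions $z_\nu-a_\nu$,
contrary to (ii).
\end{proof}

\begin{remark}
For an integer $q\ge1$, replace $\phi$ by $\phi/q$ in \eqref{eq:domain}, and replace
$w^{k_j}$ by $w^{qk_j}$ in Lemma~\ref{lem:uj} and Proposition~\ref{prop:functional}.
The proof goes through unchanged. As $q\to\infty$, the defining functions converge in
$C^r$ on compact sets to the convex function $|w|^2+\kappa(|x|^2)-1$. So there are
counterexamples arbitrarily $C^r$-close to a smooth convex domain.
\end{remark}

\section{A smooth domain on which the cluster value theorem fails}

If the point $a$ is allowed to lie on the boundary, the bidisc need not be rough, and
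the boundary can be made $C^\infty$.

\begin{proposition}\label{prop:smooth}
There are a bounded domain $\Omega\Subset\C^4$ with a plurisubharmonic defining function
of class $C^\infty$, and $u\in H^\infty(\Omega)$ with $|u|\le C(|z_1|+|z_2|)$, such that
\begin{equation}\label{eq:three}
 z_1h_1+z_2h_2+(1-u)h_3=1
\end{equation}
has no solution in $H^p(\Omega)^3$ for any $p>2$. The generators satisfy
\eqref{eq:data}, and the cluster value theorem fails on $\Omega$.
\end{proposition}

\begin{proof}
Write $z=(x,w)$ and $x=(s,t,\zeta)$, and take $R=3$ in \eqref{eq:domain}. The symbols
$\eta_j$, $F_j$, $k_j$ and $u_j$ are given new meanings in this proof. For $j\ge2$ put
\[
 D_j=j^2,\qquad \eta_j=2^{-D_j},\qquad F_j=s^{D_j}-t^{D_j},\qquad
 q_j=\bigl(2^{j+3}(\zeta-2^{-j})\bigr)^{4D_j}.
\]
Let $B_j$ and $B_j'$ be the discs in the $\zeta$-plane with center $2^{-j}$ and radii
$2^{-j-2}$ and $2^{-j-4}$. The $B_j$ are pairwise disjoint. We have
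$|q_j|\ge16^{D_j}$ outside $B_j$, and $|q_j|\le16^{-D_j}$ on $B_j'$. With both widths
equal to $1$, the function
\[
 \Phi_j=\M\bigl(\tfrac12\log(|F_j|^2+\eta_j^2),\ \log|q_j|\bigr)
\]
is smooth and plurisubharmonic on $\C^3$. It equals its first argument when
$\zeta\in B_j'$. It equals its second argument when $|x|<4$ and $\zeta\notin B_j$.

Choose positive integers $k_j$, each dividing the next, which grow so fast that
\[
 \sum_{i>j}k_i^{-1}\|\Phi_i\|_{C^i(\{|x|\le i+4\})}\le k_j^{-1}.
\]
Then $\phi=\sum\Phi_j/k_j$ is smooth and plurisubharmonic on $\C^3$. Let $\Omega$ be the
corresponding domain \eqref{eq:domain}. With the polynomials
$Q_j=\prod_{i<j}q_i^{k_j/k_i}$ we have, for $|x|<4$,
\begin{align}
 k_j\phi&\ge\log|Q_j|+\Phi_j-1,\label{eq:lower}\\
 k_j\phi&\le\log|Q_j|+\tfrac12\log(|F_j|^2+\eta_j^2)+1
 \qquad\text{if }\zeta\in B_j'.\label{eq:upper}
\end{align}

Put $u_j=8w^{k_j}Q_jF_j$. By \eqref{eq:lower}, $|w^{k_j}Q_j|\le e^{1-\Phi_j}$ on $\Omega$.
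Hence, on $\Omega$,
\[
 |u_j|\le C,\qquad |u_j|\le C\bigl(2\max(|s|,|t|)\bigr)^{D_j},\qquad
 |u_j|\le C4^{-D_j}\quad\text{if }\zeta\notin B_j .
\]
So $u=\sum u_j$ is bounded and holomorphic, and $|u|\le C(|s|+|t|)$. In particular, the
generators satisfy \eqref{eq:data}. The bound $C4^{-D_j}$ for $\zeta\notin B_j$ also
holds for $w^{k_j}Q_js^{D_j-1}$ and $w^{k_j}Q_jt^{D_j-1}$. Therefore
\begin{equation}\label{eq:others}
 u-u_j=s\alpha_j+t\alpha_j'\quad\text{on }\Omega\cap\{\zeta\in B_j\},
\end{equation}
where $\alpha_j$ and $\alpha_j'$ are holomorphic and bounded independently of $j$.

Suppose that \eqref{eq:three} has a solution in $H^p(\Omega)^3$, where $2<p<\infty$. Fix
$j$, write $D=D_j$, $\eta=\eta_j$, $k=k_j$, and let
\[
 W=\{x:\ |s|<2,\ |t|<2,\ |F_j|>\eta,\ \zeta\in B_j'\}\subset\{|x|<3\}.
\]
For $x\in W$, \eqref{eq:upper} shows that the $k$ roots $w$ of $u_j(x,w)=1$ satisfy
\[
 (|w|e^{\phi(x)})^k\le e\sqrt2/8<\tfrac12 .
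\]
Let $b_1(x)$ and $b_2(x)$ be the mean values of $h_1-\alpha_jh_3$ and
$h_2-\alpha_j'h_3$ over these roots. These functions are holomorphic on $W$, and
\eqref{eq:three} and \eqref{eq:others} give
\begin{equation}\label{eq:Bezout}
 sb_1+tb_2=1\quad\text{on }W .
\end{equation}
The fiber of $\Omega$ over $x\in W$ is the disc of radius $e^{-\phi(x)}$. The mean of its
Poisson kernels at the $k$ roots is at most $(1+\frac12)/(1-\frac12)=3$. Hence
$|b_1(x)|^p\le C\|h(x,\cdot)\|_{H^p}^p$, the norm being taken on this disc. Over
$\{|x|<3\}$ the level sets of $\rho$ near $\partial\Omega$ are circle bundles, so
integration in $x$ gives
\[
 \int_W|b_1|^p\,dV\le C .
\]

Let $(s,t)\in\Sigma(D,2\eta)$ with $|s|=1$. For a small absolute constant $c$, the set
\[
 \{(s',t'):\ |s'-s|<c/D,\ |t'/s'-t/s|<c\eta/D\}\times B_j'
\]
lies in $W$. It is a polydisc in the coordinates $(s',t'/s',\zeta)$, whose Jacobian is
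comparable to $1$. At the other points of $\Sigma(D,2\eta)$ we have $|t|\ge1$, and we
interchange the roles of $s$ and $t$. The submean inequality gives
\[
 |b_1(s,t,2^{-j})|^p\le C4^jD^4\eta^{-2}\quad\text{on }\Sigma(D,2\eta).
\]
Now apply $I_-$ to \eqref{eq:Bezout} at $\zeta=2^{-j}$. By Lemma~\ref{lem:holes},
\[
 1\le C\eta\,(4^jD^4\eta^{-2})^{1/p}=C(4^jj^8)^{1/p}\,2^{-(1-2/p)j^2}.
\]
For $p>2$ this is false when $j$ is large.

In particular, $z_1$, $z_2$ and $1-u$ generate a proper ideal of $H^\infty(\Omega)$, so
they are annihilated by some character. Let $a\in\C^4$ be the value of this character on
the coordinate functions. Since $\overline\Omega$ is polynomially convex,
$a\in\overline\Omega$. The character annihilates the left-hand side of
\eqref{eq:cluster}, so that equation has no bounded solution. On the other hand,
$a_1=a_2=0$, so the only cluster value of $u$ at $a$ is $0$.
\end{proof}

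\end{document}
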